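\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\bff}{\boldsymbol{f}}
\newcommand{\oo}{\omega}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\vare}{\varepsilon}

\keywords{Inviscid limit, no-slip condition, steady Navier-Stokes equations, vortex sheets, anomalous dissipation}

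\begin{document}
\title{Steady flows and the inviscid limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study steady solutions of the 2D Navier-Stokes equations with the no-slip condition, in a bounded simply connected domain, as the viscosity $\nu$ tends to zero. In the presence of linear friction we prove, with no assumption on the solutions, that they are precompact in $L^2$, that their limits are vortex sheet solutions of the Euler equations, and that the dissipation is $O(\sqrt\nu\log(1/\nu))$. Without friction we prove that the dissipation coefficient is $O(\mathrm{Re}^{-1/5})$. We also prove the inviscid limit for the implicit time discretization of the no-slip evolution problem.
\end{abstract}

\maketitle

Whether a viscous fluid that adheres to a wall approaches an ideal fluid at high Reynolds number is one of the oldest questions in hydrodynamics. The wall produces vorticity in an amount that the equations are not known to control, and the layer which carries it may leave the wall. For this reason the general results are conditional. Kato \cite{Kato} showed that convergence to a smooth Euler flow is equivalent to the vanishing of the dissipation in a layer of width $\nu$. Constantin and Vicol \cite{CV}, and Constantin, Lopes Filho, Nussenzveig Lopes and Vicol \cite{CLNV}, showed that weak limits of planar flows solve the Euler equations if the vorticity obeys certain uniform bounds in the interior. The bounds in \cite{CLNV} are weak enough to allow vortex sheets. Interior hypotheses are also used in the recent study \cite{BLN} of local dissipation. It is not known whether any of these conditions holds in general.

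In this paper we answer the question for steady planar flows with linear friction, without conditions on the solutions. Our main result (Theorem \ref{main}) says that no energy is lost in the limit, that the dissipation obeys Prandtl's $\sqrt\nu$ law up to a logarithm, and that every limit is a vortex sheet solution of the Euler equations. It applies to all solutions, attached or separated, and to walls of any shape. For the classical equations, without friction, we rule out anomalous dissipation with a power rate (Theorem \ref{undamped}). We then verify Kato's condition for general forces (Theorem \ref{kato}) and apply this to the evolution problem in discrete time (Corollary \ref{rothe}). The evolution problem in continuous time remains open.

Let $\Omega\subset\R^2$ be a bounded domain, $\nu>0$, $\gamma\ge0$ and $\bff\in L^2(\Omega)$. We consider
\begin{equation}\label{NS}
\left\{
\begin{array}{ll}
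\gamma\bu+(\bu\cdot\nabla)\bu+\nabla p=\nu\Delta\bu+\bff, & \text{ in }\Omega,\\
\dv\bu=0, & \text{ in }\Omega,\\
\bu=0, & \text{ on }\partial\Omega.
\end{array}
\right.
\end{equation}
The term $\gamma\bu$ is the Ekman friction used in models of two dimensional turbulence and ocean circulation. Let $\mathcal V$ be the space of divergence free fields in $C_c^\infty(\Omega)$. By a solution of \eqref{NS} we mean a field in the $H^1$ closure of $\mathcal V$ which satisfies the equation when tested against $\mathcal V$. Solutions exist for every $\nu$, and we do not assume that they are unique. We write $\nabla^\perp=(-\partial_2,\partial_1)$, $\curl=\nabla^\perp\cdot$, and $\|\cdot\|_p$ for the $L^p$ norm.

\begin{definition}\label{weak}
A field $\bu$ in the $L^2$ closure of $\mathcal V$ is a \emph{weak solution} of the steady Euler equations, with friction $\gamma$ and force $\bff$, if
\[
\int_\Omega(\gamma\bu\cdot\Phi-\bu\otimes\bu:\nabla\Phi)\,dx=\int_\Omega\bff\cdot\Phi\,dx\qquad\text{for all }\Phi\in\mathcal V.
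\]
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $\Omega$ be bounded and simply connected, let $\gamma>0$, and let $\|\curl\bff\|_\infty\le G$.
\begin{enumerate}
\item There is $C=C(|\Omega|,\gamma,G)$ such that every solution of \eqref{NS} with $\nu\le1/2$ satisfies
\[
\nu\int_\Omega|\nabla\bu|^2\,dx\le C\sqrt\nu\,\log(1/\nu).
\]
\item Every sequence $\bu^n$ of solutions with viscosities $\nu_n\to0$ has a subsequence which converges strongly in $L^2(\Omega)$. The limit $\bu^\infty$ is a weak solution in the sense of Definition \ref{weak}, and $\gamma\|\bu^\infty\|_2^2=\int\bff\cdot\bu^\infty$.
\item Extend $\bu^\infty$ by zero to $\R^2$. Then $\bu^\infty=\nabla^\perp\psi^\infty$, with $\psi^\infty$ continuous and zero outside $\Omega$, and $\curl\bu^\infty$ is a measure of total variation at most $2G|\Omega|/\gamma$. On $\{\psi^\infty\ne0\}$ this measure is a function bounded by $G/\gamma$.
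\end{enumerate}
\end{theorem}

Without friction the force does not bound the energy, and it is customary to measure the dissipation against the velocity of the flow itself.

\begin{theorem}\label{undamped}
Let $\Omega$ be bounded and simply connected, let $\gamma=0$, and let $\|\curl\bff\|_\infty\le G$. Every solution of \eqref{NS} with $\|\bu\|_2\le U_0$ satisfies
\[
\nu\int_\Omega|\nabla\bu|^2\,dx\le C(|\Omega|,U_0,G)\,\nu^{1/5}.
\]
Suppose next that $\bff=F\bff_0$, where $F\in\R$ and $\curl\bff_0$ is bounded and not identically zero. Set $\ell=|\Omega|^{1/2}$, $U=\|\bu\|_2/\ell$ and $\mathrm{Re}=U\ell/\nu$. Then, for every $F$ and every solution with $\mathrm{Re}\ge1$,
\begin{equation}\label{coefficient}
\frac{\nu}{|\Omega|}\int_\Omega|\nabla\bu|^2\,dx\le C(\Omega,\bff_0)\,\frac{U^3}{\ell}\,\mathrm{Re}^{-1/5}.
\end{equation}
\end{theorem}

The next result needs no bound on $\curl\bff$ and allows obstacles.

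\begin{theorem}\label{kato}
Let $\Omega$ be a smooth bounded domain and let $\gamma\ge0$. Let $\bu^n$ solve \eqref{NS} with viscosities $\nu_n\to0$ and forces $\bff^n\to\bff$ in $L^2(\Omega)$. If $\gamma=0$, assume that $\bu^n$ is bounded in $L^2(\Omega)$. Then Kato's condition holds:
\begin{equation}\label{katocond}
\nu_n\int_{\{\dist(x,\partial\Omega)<\nu_n\}}|\nabla\bu^n|^2\,dx\to0.
\end{equation}
If moreover $\bv\in C^1(\overline\Omega)$ is a weak solution in the sense of Definition \ref{weak} and $\|\nabla\bv\|_\infty<\gamma$, then $\bu^n\to\bv$ in $L^2(\Omega)$.
\end{theorem}

One step of the implicit scheme for the unforced Navier-Stokes equations,
\begin{equation}\label{scheme}
\frac{\bu^j-\bu^{j-1}}{\tau}+(\bu^j\cdot\nabla)\bu^j+\nabla p^j=\nu\Delta\bu^j,\qquad\dv\bu^j=0,\qquad\bu^j|_{\partial\Omega}=0,
\end{equation}
is a problem of the form \eqref{NS} with $\gamma=1/\tau$. This leads to the following statement.

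\begin{corollary}\label{rothe}
Let $\Omega$ be smooth, bounded and simply connected. Let $\bv(t)$ solve the unforced, time dependent Euler equations in $\Omega$, with $\curl\bv(0)$ Lipschitz. Let $\bu^j$ be any solutions of \eqref{scheme} with $\bu^0\to\bv(0)$ in $L^2(\Omega)$ as $\nu\to0$. Then, for every $T>0$,
\[
\lim_{\tau\to0}\ \limsup_{\nu\to0}\ \max_{0\le j\le T/\tau}\|\bu^j-\bv(j\tau)\|_2=0.
\]
\end{corollary}

\begin{remark}
The limits in Theorem \ref{main} have finite energy and measure vorticity, which is the class considered in \cite{CLNV}. Their vortex sheets lie on the level set $\{\psi^\infty=0\}$, which contains the wall. We do not verify the hypotheses of \cite{CLNV} on fixed compact sets. Instead we bound the vorticity where the stream function of the viscous flow is not small, and we show that the rest of the domain carries little energy.
\end{remark}

\begin{remark}
Theorem \ref{main} and the first estimate of Theorem \ref{undamped} require no regularity of $\partial\Omega$, and their constants depend on $\Omega$ only through its area. The dissipation bounds therefore hold for walls with corners, cusps, or roughness that varies with $\nu$. The power $\sqrt\nu$ and both constants in Theorem \ref{main}(3) are optimal, see Proposition \ref{example}.
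\end{remark}

\begin{remark}
For $\gamma>0$ the inviscid limit has been studied in the whole plane \cite{CR} and with stress free boundary conditions \cite{BCT,CIZ}. In those settings the vorticity is bounded in $L^2$ uniformly in $\nu$. This bound is false for \eqref{NS}.
\end{remark}

\begin{remark}
For $\gamma=0$, the argument of Doering and Foias \cite{DF} gives \eqref{coefficient} without the factor $\mathrm{Re}^{-1/5}$. Decay in $\mathrm{Re}$ is known on the torus \cite{AD}, and De Rosa and Park \cite{DP} exclude anomalous dissipation for steady flows on the torus with bounded energy and $L^2$ compact forces. These results use the enstrophy balance, to which a no-slip wall adds an uncontrolled term. We know of no earlier decaying bound for all steady flows with such walls.
\end{remark}

\begin{remark}
Steady boundary layer theory constructs particular solutions close to an attached Prandtl layer, see for instance \cite{GM,GI,FGLT}. Gui, Xie and Xu \cite{GXX} classify the smooth limits of unforced steady flows, assuming convergence in $L^\infty_{\rm loc}\cap H^1_{\rm loc}$. Here convergence is a conclusion, and no structure of the boundary layer is prescribed.
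\end{remark}

\begin{remark}
For $\gamma=0$ we do not prove that weak limits solve the Euler equations, and we have no reason to think that the exponent $1/5$ is optimal. Corollary \ref{rothe} with the two limits taken in the opposite order is the classical inviscid limit problem. Our proof does not permit this exchange.
\end{remark}

Before proving Theorems \ref{main} and \ref{undamped} we set up some notation and state the estimate on which both depend. After rescaling, $|\Omega|=1$, and either $\gamma=1$, or $\gamma=0$ and $\|\bu\|_2\le1$. We take $G>0$. In these proofs $C$ denotes constants that depend only on $G$, and ``$\nu$ small'' has the same dependence.

Since $\R^2\setminus\Omega$ is connected, $\bu=\nabla^\perp\psi$ with $\psi\in H^2_0(\Omega)$. We extend $\psi$ by zero. It is continuous, so $\{|\psi|\ge t\}$ is a compact subset of $\Omega$ for each $t>0$. The vorticity $\oo=\Delta\psi$ satisfies
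\begin{equation}\label{vort}
-\nu\Delta\oo+\bu\cdot\nabla\oo+\gamma\oo=g,\qquad g=\curl\bff,
\end{equation}
and test functions in $H^2_0(\Omega)$ are admissible in the weak form of \eqref{vort}. By interior regularity $\oo\in W^{2,q}_{\rm loc}(\Omega)$ for all $q<\infty$. In particular $\oo\in C^1(\Omega)$ and $\psi\in C^2(\Omega)$. We put
\[
D=\nu\|\nabla\bu\|_2^2=\nu\|\oo\|_2^2,\qquad\sigma=\oo\,\sgn\psi,\qquad E(t)=\int_{\{|\psi|<t\}}|\bu|^2,\qquad S(t)=\sup_{\{|\psi|\ge t\}}\sigma_+,
\]
where $\sigma_\pm=\max(\pm\sigma,0)$ and the supremum over the empty set is zero. Testing \eqref{vort} with $-\psi$ gives $D+\gamma\|\bu\|_2^2\le G\|\psi\|_1\le C\|\bu\|_2$. Hence
\begin{equation}\label{basic}
\|\bu\|_2+D\le C,
\end{equation}
and the dissipation bounds need to be proved only for small $\nu$.

Fix a smooth even function $k_1$, nonincreasing on $[0,\infty)$, with $k_1=1$ on $[0,1]$, $k_1=0$ on $[2,\infty)$ and $|k_1'|\le2$. Set
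\[
k_t(r)=k_1(r/t),\qquad\eta_t(r)=\int_0^{|r|}(1-k_t).
\]
Under an integral sign these functions and their derivatives are evaluated at $\psi$. We say that a connected open subset of $\Omega$ \emph{reaches the wall} if its closure meets $\partial\Omega$.

\begin{lemma}\label{identities}
Let $t>0$, $k=k_t$ and $\eta=\eta_t$. Then
\begin{equation}\label{energy}
\int k\,(\nu\oo^2+\gamma|\bu|^2)+\nu\int|k'|\,\sigma_-|\bu|^2\le2Gt+\frac{2\nu}{t}S(t)E(2t).
\end{equation}
For every convex $\beta\in C^{1,1}(\R)$,
\begin{equation}\label{renorm}
\nu\int\eta\,\beta''(\oo)|\nabla\oo|^2+\int\eta\,\beta'(\oo)(\gamma\oo-g)=\nu\int\beta(\oo)\big((1-k)\sigma+|k'||\bu|^2\big).
\end{equation}
If $\gamma=1$ and $\lambda\ge G$, every component of $\{\oo>\lambda\}$ and of $\{\oo<-\lambda\}$ reaches the wall.
\end{lemma}

\begin{proof}
Let $H(r)=\int_0^rk$, so that $|H|\le2t$ and $H(\psi)\in H^2_0(\Omega)$. Test \eqref{vort} with $-H(\psi)$. The transport term vanishes because $\bu\cdot\nabla\psi=0$, and we get
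\[
\int k\,(\nu\oo^2+\gamma|\bu|^2)+\nu\int k'\oo|\bu|^2=-\int gH(\psi).
\]
Since $k'(\psi)\oo=-|k'(\psi)|\sigma$, this gives \eqref{energy}. For \eqref{renorm}, test with $\eta(\psi)\beta'(\oo)$ and use $\Delta\eta(\psi)=(1-k)\sigma+|k'||\bu|^2$. Finally, suppose that a component $W$ of $\{\pm\oo>\lambda\}$ has compact closure in $\Omega$. Testing with $\theta=(\pm\oo-\lambda)1_W$ gives $\nu\int|\nabla\theta|^2+\int\theta^2\le0$, which is impossible.
\end{proof}

Inequality \eqref{energy} expresses the fact that in a steady flow energy crosses a streamline only by viscous stress. To exploit it we need an upper bound for $\sigma$ on streamlines close to the wall. This is provided by the next lemma.

\begin{lemma}\label{key}
\begin{enumerate}
\item[(a)] Let $\gamma=1$. For each $C_1>0$ there is $C_2=C_2(C_1,G)$ such that, for small $\nu$,
\[
t\ge C_2\sqrt\nu\log(1/\nu)\quad\text{and}\quad E(2t)\le2C_1t\qquad\text{imply}\qquad S(t)\le4G.
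\]
\item[(b)] Let $\gamma=0$ and $\|\bu\|_2\le1$. There is $K=K(G)$ such that $S(\nu^{1/5})\le K\nu^{-3/5}$ for small $\nu$.
\end{enumerate}
\end{lemma}

\begin{remark}
Balances over closed streamlines go back to Prandtl and Batchelor \cite{Ba}, and truncations of the stream function are also used in \cite{DNY}. The homogenization of a transported quantity inside closed streamlines was described by Rhines and Young \cite{RY} and analyzed for given smooth cellular flows in \cite{NPR}. The use of the maximum principle to produce long curves on which the vorticity is controlled is familiar from the exterior problem \cite{GW,Am}. The point of Lemma \ref{key} is that it requires nothing of the streamline pattern except an energy bound.
\end{remark}

We first deduce the two theorems, and prove Lemma \ref{key} afterwards.

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{basic} we can fix $C_1\ge4G$, depending only on $G$, with $\|\bu\|_2^2\le C_1$. Let $\delta=C_2\sqrt\nu\log(1/\nu)$. We claim that, for small $\nu$,
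\begin{equation}\label{linear}
E(t)\le C_1t\quad\text{for all }t\ge\delta,\qquad\text{and}\qquad S(\delta)\le4G.
\end{equation}
The first inequality is clear for $t\ge1$. If it holds at $2t$, with $t\ge\delta$, then Lemma \ref{key}(a) gives $S(t)\le4G$, and \eqref{energy} gives
\[
E(t)\le2Gt+16GC_1\nu\le C_1t.
\]
Thus \eqref{linear} follows by downward induction. With $k=k_\delta$ and $\eta=\eta_\delta$, inequality \eqref{energy} now yields
\begin{equation}\label{inner}
\nu\int k\,\oo^2+\nu\int|k'|\,\sigma_-|\bu|^2\le C\delta.
\end{equation}

To estimate the remaining dissipation, let $\theta=(|\oo|-G)_+$. Use \eqref{renorm} with $\beta(0)=0$ and $\beta'(r)=\sgn(r)\min\{1,(|r|-G)_+/\vare\}$, drop the first term, and let $\vare\to0$. We obtain
\[
\int\eta\,\theta+\nu\int(1-k)\,\theta\sigma_-\le\nu\int(1-k)\,\theta\sigma_++\nu\int|k'|\,\theta|\bu|^2.
\]
On $\{|\psi|\ge\delta\}$ we have $\theta\sigma_+\le12G^2$ and $\theta\le\sigma_-+4G$. By \eqref{linear} and \eqref{inner}, the right-hand side is at most $C\delta$. On the same set, $\oo^2\le2\theta\sigma_-+16G^2$. Hence $\nu\int(1-k)\oo^2\le C\delta$. Adding \eqref{inner} we find $D\le C\delta$, which proves (1).

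We have also shown that $\int\eta\,\theta\le C\delta$. Since $\eta(\psi)\ge|\psi|-2\delta$ and $\|\theta\|_2^2\le C\delta/\nu$, interpolation between $L^1$ and $L^2$ gives, for $t\ge4\delta$,
\begin{equation}\label{fourthirds}
\|\theta\|_{L^{4/3}(\{|\psi|\ge t\})}\le C\Big(\frac\delta t\Big)^{1/2}\Big(\frac\delta\nu\Big)^{1/4}\le Ct^{-1/2}\nu^{1/8}\log^{3/4}(1/\nu).
\end{equation}
For fixed $t$ this tends to zero with $\nu$.

Next we show that the stream functions are equicontinuous. Fix $t>0$, and let $\nu$ be so small that $4\delta\le t$ and the right-hand side of \eqref{fourthirds} is at most $1$. Let $z\in\R^2$ and $0<\rho<1/4$. Writing $\int|\nabla\psi|^2\le C$ in polar coordinates (the Courant-Lebesgue lemma), we find $r\in(\rho,\sqrt\rho)$ such that $B=B_r(z)$ satisfies
\begin{equation}\label{CL}
\osc_{\partial B}\psi\le C\big(\log(1/\rho)\big)^{-1/2}.
\end{equation}
Let $m=\max_{\partial B}\psi$. Suppose first that $m\ge-t$. The function $(\psi-\max\{m,t\})_+$ vanishes on $\partial B$, and its Laplacian is at least $-|\oo|1_{\{\psi>t\}}$. The Green's function of $B$ has $L^4$ norm at most $Cr^{1/2}$, so \eqref{fourthirds} gives
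\[
\psi\le m+2t+Cr^{1/2}\quad\text{in }B.
\]
Suppose now that $m<-t$. Then $\partial B\subset\Omega$, and $B\subset\Omega$ because $\Omega$ is simply connected. By \eqref{linear}, $\oo\ge-4G$ on $\partial B$. By the last assertion of Lemma \ref{identities}, the same holds in $B$. Hence $\psi\le m+Gr^2$ in $B$. The minimum of $\psi$ is treated in the same way, and we conclude that
\[
\limsup_{n\to\infty}\ \sup_z\ \osc_{B_\rho(z)}\psi^n\le C\big(\log(1/\rho)\big)^{-1/2}+C\rho^{1/4}+4t.
\]
As $t$ is arbitrary, the Arzel\`a-Ascoli theorem applies. Along a subsequence, $\psi^n\to\psi^\infty$ uniformly and $\bu^n\rightharpoonup\bu^\infty=\nabla^\perp\psi^\infty$ in $L^2$.

Fix $t>0$ again. For large $n$, a fixed neighborhood of the compact set $\{|\psi^\infty|\ge t\}$ lies in $\{|\psi^n|\ge t/2\}$. There $\oo^n$ is bounded in $L^{4/3}$ by \eqref{fourthirds}. By interior elliptic estimates and the Rellich theorem, $\bu^n\to\bu^\infty$ in $L^2(\{|\psi^\infty|\ge t\})$. The complementary set lies in $\{|\psi^n|<2t\}$, so by \eqref{linear} the integral of $|\bu^n|^2$ over it is at most $2C_1t$. The same bound holds for $\bu^\infty$ by lower semicontinuity. Letting $t\to0$, we see that $\bu^n\to\bu^\infty$ in $L^2(\Omega)$. We can now pass to the limit in \eqref{NS} and, using (1), in the identity $D+\|\bu^n\|_2^2=\int\bff\cdot\bu^n$. This proves (2).

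By \eqref{fourthirds}, $|\Delta\psi^\infty|\le G$ on the open set $\{\psi^\infty\ne0\}$. The functions $\eta^\pm=\eta_t(\psi^\infty)1_{\{\pm\psi^\infty>0\}}$ have compact support in this set. On $\{\pm\psi^\infty>0\}$,
\[
\Delta\eta^\pm=\pm(1-k_t(\psi^\infty))\Delta\psi^\infty+|k_t'(\psi^\infty)||\bu^\infty|^2\ge-G.
\]
Since $\int\Delta\eta^\pm=0$, it follows that $\|\Delta\eta^\pm\|_1\le2G|\{\pm\psi^\infty>0\}|$. Finally, $\eta^+-\eta^-\to\psi^\infty$ uniformly as $t\to0$, so $\Delta\psi^\infty$ is a measure of total variation at most $2G$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{undamped}]
Put $\delta=\nu^{1/5}$ and $s_0=K\nu^{-3/5}$, so that $\nu s_0=K\delta^2$. By Lemma \ref{key}(b), $\sigma\le s_0$ on $\{|\psi|\ge\delta\}$. Since $E\le1$, inequality \eqref{energy} gives
\begin{equation}\label{inner0}
\nu\int k_t\,\oo^2+\nu\int|k_t'||\oo||\bu|^2\le C\delta\qquad\text{for }t=\delta\text{ and }t=3\delta.
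\end{equation}

Let $\lambda=4s_0$, and define $\beta$ by $\beta(0)=0$ and $\beta'(r)=\max\{-\lambda,\min\{r,\lambda\}\}$. Then $0\le\beta(r)\le\min\{r^2/2,\lambda|r|\}$, and $\beta(r)\ge\lambda|r|/2$ for $|r|\ge\lambda$. With $\xi=\beta'(\oo)$, $k=k_\delta$ and $\eta=\eta_\delta$, identity \eqref{renorm} reads
\[
\nu\int\eta|\nabla\xi|^2+\nu\int(1-k)\beta(\oo)\sigma_-=\int\eta\,g\,\xi+\nu\int(1-k)\beta(\oo)\sigma_++\nu\int|k'|\beta(\oo)|\bu|^2.
\]
The three terms on the right are bounded, respectively, by
\[
G\|\psi\|_2\|\oo\|_2\le Cs_0(\delta D)^{1/2},\qquad s_0D/2,\qquad Cs_0\delta.
\]
The second term on the left is at least $2s_0D_1$, where
\[
D_1=\nu\int_{\{|\psi|\ge2\delta,\ |\oo|\ge\lambda\}}\oo^2,
\]
because $\sigma<0$ on this set. Moreover $\eta(\psi)\ge\delta$ where $|\psi|\ge3\delta$. Therefore
\[
D_1\le\frac D4+C(\delta D)^{1/2}+C\delta,\qquad\nu^2\int_{\{|\psi|\ge3\delta\}}|\nabla\xi|^2\le C\delta(D+\delta).
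\]
An integration by parts now gives
\[
D_2:=\nu\int(1-k_{3\delta})\,\xi\oo=-\nu\int(1-k_{3\delta})\nabla\xi\cdot\nabla\psi+\nu\int k_{3\delta}'\,\xi|\bu|^2\le C(\delta D)^{1/2}+C\delta.
\]
Since $\oo^2\le\xi\oo+\oo^21_{\{|\oo|\ge\lambda\}}$, we conclude from \eqref{inner0} that
\[
D\le\nu\int k_{3\delta}\,\oo^2+D_1+D_2\le\frac D4+C(\delta D)^{1/2}+C\delta.
\]
Hence $D\le C\delta$, which is the first assertion.

For the second we argue as in \cite{DF}. Choose $\Phi\in\mathcal V$ with $\int\bff_0\cdot\Phi=1$. Testing \eqref{NS} with $\Phi$ gives $|F|\le C(\Omega,\bff_0)(U^2+\nu U)$. If $\mathrm{Re}\ge1$, then $\bu/U$ solves \eqref{NS} with viscosity $\nu/U$ and with a force $F\bff_0/U^2$ whose curl is bounded in terms of $\Omega$ and $\bff_0$. The first assertion, applied to $\bu/U$, gives \eqref{coefficient}.
\end{proof}

We turn to Lemma \ref{key}. The mechanism is as follows. If a band of streamlines is crossed by one curve of high vorticity and by another of low vorticity, then somewhere the vorticity must increase along the flow. Only viscosity or the force can produce this increase, and in a band of moderate energy they are too weak to do so.

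\begin{proof}[Proof of Lemma \ref{key}]
If $R$ is a reflection, the substitution $(\psi,g)\mapsto(-\psi\circ R,-g\circ R)$ preserves \eqref{vort} and replaces $\sigma$ by $\sigma\circ R$. It is therefore enough to estimate the nonincreasing function
\[
M(t)=\sup_{\{\psi\ge t\}}\oo_+.
\]
We start from a crude bound: there is an absolute constant $N\ge1$ such that
\begin{equation}\label{crude}
M(\sqrt\nu)\le\nu^{-N}\qquad\text{for small }\nu.
\end{equation}
Indeed, by \eqref{basic} and the Sobolev and Morrey inequalities, $\|\oo\|_2$, $\|\bu\|_8$ and the $C^{1/2}$ seminorm of $\psi$ are at most $C\nu^{-1/2}$. So if $\psi(x)\ge\sqrt\nu$, then $B_{\nu^3}(x)\subset\Omega$. In this disc $\nu\Delta\oo=\dv(\bu\oo)+\gamma\oo-g$. Since $\bu\oo\in L^{8/5}$, interior estimates give $\oo\in W^{1,8/5}\subset L^8$ in the disc of half the radius. Then $\bu\oo\in L^4$, and so $\oo\in W^{1,4}\subset L^\infty$ in a smaller disc. Each step costs a fixed power of $1/\nu$, and \eqref{crude} follows.

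We will also use an elementary inequality. Let $\zeta$ be Lipschitz with compact support, let $A\subset\R^2$ be open, and let $\lambda>0$. If every horizontal or vertical line that meets $A$ contains a point where $\zeta\ge\lambda$, then
\begin{equation}\label{projection}
|A|^{1/2}\le\lambda^{-2}\|\zeta\|_2\|\nabla\zeta\|_2.
\end{equation}
To see this, note that the variation of $\zeta^2$ along each such line is at least $2\lambda^2$. Hence both coordinate projections of $A$ have length at most the right-hand side of \eqref{projection}.

We now describe the basic construction. Let $a,h,s>0$, and let $\CC$ be a component of $\{\psi>a\}$ on which $\oo\le2s$. Put
\[
J=\int_{\CC\cap\{\psi<a+2h\}}|\bu|^2,\qquad G_s=(G-\gamma s/4)_+.
\]
Let $\tilde\psi$ equal $\psi$ on $\CC$ and $a$ on $\R^2\setminus\CC$, and let $O$ be the unbounded component of $\{\tilde\psi<a+h\}$. As $\R^2\setminus\Omega$ is connected, it is contained in $O$. Thus $\R^2\setminus O$ is a compact subset of $\Omega$, and every set that reaches the wall meets $O$. Define
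\[
\chi=\frac{\tilde\psi-a}{h}\ \text{ in }O,\qquad\chi=1\ \text{ in }\R^2\setminus O,\qquad\vartheta=\min\{(\oo-s/4)_+,2s\},\qquad w=\chi\vartheta.
\]
The function $\chi$ is Lipschitz, with compact support in $\Omega$. It satisfies $\bu\cdot\nabla\chi=0$ and $|\nabla\chi|\le h^{-1}|\bu|1_{\CC\cap\{\psi<a+h\}}$ almost everywhere.

Test \eqref{vort} with $\chi^2\vartheta$. The transport term vanishes. Where $\nabla\chi\ne0$ we have $\oo\le2s$, so $\vartheta\nabla\oo=\vartheta\nabla\vartheta$ there, and the viscous term equals $\nu\int|\nabla w|^2-\nu\int\vartheta^2|\nabla\chi|^2$. Where $\vartheta>0$ we have $g-\gamma\oo\le G_s-\gamma\vartheta$. Hence
\begin{equation}\label{cacc}
\nu\int|\nabla w|^2+\gamma\int w^2\le\frac{4\nu s^2J}{h^2}+2sG_s.
\end{equation}

\begin{claim}\label{crossing}
There is an absolute constant $c_0>0$ with the following property. Suppose that $\nu J\le c_0h^3$ and $G_s\le c_0hs$, and let $\CC'$ be a component of $\CC\cap\{\psi>a+2h\}$. Then $\CC'$ cannot be joined to $O$ both by a path in $\{\oo>3s/4\}$ and by a path in $\{\oo<s/2\}$.
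\end{claim}

\begin{proof}[Proof of Claim \ref{crossing}]
Suppose that both paths exist. Connecting their ends inside $\CC'$ and inside $O$, we obtain a closed curve $\Gamma$. Let $\tilde\oo\in C_c(\Omega)$ agree with $\oo$ on $\overline\CC$ and on the two paths. Consider the continuous map $\mathcal F=(\tilde\psi,\tilde\oo):\R^2\to\R^2$ and the rectangle
\[
Q=(a+h,a+2h)\times(s/2,3s/4).
\]
The curve $\mathcal F\circ\Gamma$ consists of four arcs. They lie, in turn, in the half planes above, to the left of, below, and to the right of $Q$. So $\mathcal F\circ\Gamma$ winds once around $Q$.

The open set $\mathcal F^{-1}(Q)$ is contained in $\CC$ and does not meet $\Gamma$. For each of its components $P$ we have $\mathcal F(\partial P)\subset\partial Q$. Thus the Brouwer degree $d_P=\deg(\mathcal F,P,q)$ is independent of $q\in Q$, and only finitely many $d_P$ are nonzero. Let $n_P$ be the winding number of $\Gamma$ around the points of $P$. By additivity and the product formula for the degree \cite[Chapter 1]{De}, the winding number of $\mathcal F\circ\Gamma$ around $Q$ is $\sum_Pn_Pd_P$. So some $d_P$ is nonzero. On the other hand $\sum_Pd_P=0$, because $\mathcal F$ is constant outside $\Omega$. Hence there is a component $P$ with $d_P\ge1$.

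Choose $\varphi\in C_c^\infty(Q)$ with $0\le\varphi\le1$, $\int\varphi\ge hs/16$, $|\partial_1\varphi|\le C/h$ and $|\partial_2\varphi|\le C/s$. In this proof $C$ is absolute. On $P$ we have $\mathcal F=(\psi,\oo)$, $\det\nabla\mathcal F=\bu\cdot\nabla\oo$ and $\nabla\oo=\nabla w$. We use the integral formula for the degree, and then test \eqref{vort} with $\varphi(\psi,\oo)1_P$:
\begin{align*}
\frac{hs}{16}\le d_P\int\varphi&=\int_P\varphi(\psi,\oo)\,\bu\cdot\nabla\oo\\
&=-\nu\int_P\nabla\oo\cdot\nabla\big[\varphi(\psi,\oo)\big]+\int_P\varphi(\psi,\oo)(g-\gamma\oo)\\
&\le C\nu\Big(\frac{\|\nabla w\|_2^2}{s}+\frac{\|\nabla w\|_2J^{1/2}}{h}\Big)+G_s.
\end{align*}
By Young's inequality and \eqref{cacc}, the last line is at most $C(\nu sJ/h^2+G_s)\le2Cc_0hs$. This is a contradiction if $c_0$ is small.
\end{proof}

With friction, the maximum principle provides the path of high vorticity. It need not provide the path of low vorticity, and we compensate for this by an iteration of De Giorgi type.

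\begin{claim}\label{halving}
Let $\gamma=1$. There is $K_0=K_0(G)$ such that, for all $a,h>0$,
\[
\nu\int_{\{a<\psi<a+2h\}}|\bu|^2\le c_0h^3\qquad\text{implies}\qquad M(a+2h+K_0\sqrt\nu)\le\max\{4G,M(a)/2\}.
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{halving}]
Let $s=\max\{4G,M(a)/2\}$, so that $G_s=0$ and $\oo\le2s$ on $\{\psi>a\}$. Put $K_1=\max\{128G,(2G/c_0)^{1/2}\}$ and $K_0=5K_1$. Suppose that there is a point $x$ with
\[
\psi(x)\ge a+2h+K_0\sqrt\nu,\qquad\oo(x)>s.
\]
For $a\le t<\psi(x)$, let $\CC_t$ be the component of $\{\psi>t\}$ that contains $x$. By Lemma \ref{identities}, the component of $\{\oo>s\}$ that contains $x$ reaches the wall. So whenever we apply Claim \ref{crossing} with $x\in\CC'$, the path of high vorticity exists, and the conclusion is that no path in $\{\oo<s/2\}$ joins $\CC'$ to $O$.

Apply this first with $\CC=\CC_a$, and set $t_0=a+2h$. Every component of $\{\oo<-G\}$ reaches the wall, so none of them can meet $\CC_{t_0}$. That is,
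\[
\Delta\psi\ge-G\quad\text{in }\CC_{t_0}.
\]

Now let $t\ge t_0$ and $l=K_1(\nu|\CC_t|)^{1/2}$, and suppose that $t+2l<\psi(x)$. Perform the basic construction with $(t,l,\CC_t)$ in place of $(a,h,\CC)$. Then
\[
J=-\int_{\CC_t}\min\{\psi-t,2l\}\,\Delta\psi\le2Gl|\CC_t|,
\]
so $\nu J\le2Gl^3/K_1^2\le c_0l^3$. Hence no path in $\{\oo<s/2\}$ joins $\CC_{t+2l}$ to $O$.

Follow a ray from any point of $\CC_{t+2l}$ until it first meets $\overline O$. On this closed segment $\chi=1$. The segment contains a point where $\oo\ge s/2$, since otherwise it could be prolonged into $O$ within $\{\oo<s/2\}$. At that point $w\ge s/4$. By \eqref{projection} and \eqref{cacc},
\[
|\CC_{t+2l}|^{1/2}\le\frac{16}{s^2}\cdot\frac{\nu\|\nabla w\|_2^2+\|w\|_2^2}{2\sqrt\nu}\le\frac{32\sqrt\nu\,J}{l^2}\le\frac{64G}{K_1}|\CC_t|^{1/2}\le\frac12|\CC_t|^{1/2}.
\]

Define $t_{i+1}=t_i+2K_1(\nu|\CC_{t_i}|)^{1/2}$. By induction, $|\CC_{t_i}|\le4^{-i}$ and $t_{i+1}\le t_0+4K_1\sqrt\nu<\psi(x)$ for all $i$. But all the sets $\CC_{t_i}$ contain a fixed neighborhood of $x$, a contradiction.
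\end{proof}

We can now prove (a). Let $n=\lceil4N\log(1/\nu)\rceil$, so that $2^{-n}\nu^{-N}\le\nu$. Divide $[t/2,t]$ into $2n$ intervals $I$ of length $t/(4n)$. At least $n$ of them satisfy
\[
\int_{\{\psi\in\operatorname{int}I\}}|\bu|^2\le\frac{2C_1t}{n}.
\]
Take $h=t/(16n)$. If $C_2$ is large, then
\[
t/2\ge\sqrt\nu,\qquad2h+K_0\sqrt\nu\le\frac{t}{4n},\qquad\nu\,\frac{2C_1t}{n}\le c_0h^3.
\]
So Claim \ref{halving} applies on each of these $n$ intervals, with $a$ its left endpoint. Since $M$ is nonincreasing, \eqref{crude} gives $M(t)\le\max\{4G,2^{-n}\nu^{-N}\}=4G$ for small $\nu$.

Without friction there is no maximum principle for \eqref{vort}. The energy bound provides a substitute at large amplitudes.

\begin{claim}\label{substitute}
Let $\gamma=0$ and $\|\bu\|_2\le1$. There is $K=K(G)$ such that the following holds for $s\ge K\nu^{-3/5}$. If $\oo(x)>s$, the component of $\{\oo>3s/4\}$ that contains $x$ reaches the wall. If $\oo(x)\le0$, the component of $\{\oo<s/2\}$ that contains $x$ reaches the wall.
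\end{claim}

\begin{proof}[Proof of Claim \ref{substitute}]
Let $(v,\lambda)=(\oo,3s/4)$ in the first case and $(v,\lambda)=(-\oo,-s/2)$ in the second. In both cases $v(x)>\lambda+s/4$, and $\oo\ge s/4$ where $\lambda\le v\le\lambda+s/4$. Suppose that the component $W$ of $\{v>\lambda\}$ containing $x$ has compact closure in $\Omega$, and let $A(c)=|W\cap\{v>c\}|$.

For $\lambda\le c<c+d\le\lambda+s/4$, set
\[
\zeta=\big(\min\{v-c,\,c+d-v\}\big)_+1_W.
\]
Testing \eqref{vort} with $\min\{(v-c)_+,d\}1_W$ gives $\nu\|\nabla\zeta\|_2^2\le GdA(c)$. Also
\[
\frac s4\int\zeta\le\int\zeta\,\Delta\psi=-\int\nabla\zeta\cdot\nabla\psi\le\|\nabla\zeta\|_2,
\]
and $\zeta\le d/2$, so $\|\zeta\|_2^2\le(2d/s)\|\nabla\zeta\|_2$. Every line that meets $W\cap\{v>c+d\}$ contains a point where $\zeta=d/2$. By \eqref{projection},
\[
A(c+d)\le\frac{16}{d^4}\|\zeta\|_2^2\|\nabla\zeta\|_2^2\le\frac{32}{s}\Big(\frac{GA(c)}{\nu d}\Big)^{3/2}.
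\]
With $d=256^{2/3}G\nu^{-1}s^{-2/3}A(c)^{1/3}$, the right-hand side is $A(c)/8$. Iterate, starting from $c=\lambda$. The sum of the successive increments $d$ is at most $2\cdot256^{2/3}G\nu^{-1}s^{-2/3}$, which is at most $s/4$ if $K$ is large. So the iteration continues indefinitely and gives $A(\lambda+s/4)=0$. This contradicts $v(x)>\lambda+s/4$.
\end{proof}

To prove (b), let $h=(\nu/c_0)^{1/3}$, $a>0$ and $s=\max\{K\nu^{-3/5},M(a)/2\}$. For small $\nu$ the hypotheses of Claim \ref{crossing} hold, because $J\le1$ and $G\le c_0hs$. Suppose that $\oo>s$ at some point of a component $\CC'$ of $\{\psi>a+2h\}$. The function $\psi$ attains its maximum over $\overline{\CC'}$ inside $\CC'$, and $\oo\le0$ at that point. Claim \ref{substitute} then gives both of the paths forbidden by Claim \ref{crossing}. Therefore
\[
M(a+3h)\le\max\{K\nu^{-3/5},M(a)/2\}.
\]
We iterate this $n=\lceil4N\log(1/\nu)\rceil$ times, starting from \eqref{crude}. Since $\sqrt\nu+3nh\le\nu^{1/5}$ for small $\nu$, we obtain (b).
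\end{proof}

The proof of Theorem \ref{kato} is independent of Lemma \ref{key}. It uses the energy balance between streamlines, modified near the points where energy concentrates in the sense of Lions \cite{Li}.

\begin{proof}[Proof of Theorem \ref{kato}]
We omit the index $n$ where possible, and $C$ now denotes constants independent of $n$ and of the parameters chosen below. The energy identity shows that $\|\bu\|_2$ and $\nu\|\nabla\bu\|_2^2$ are bounded. Extend $\bu$ by zero and write $\bu=\nabla^\perp\psi$. Then $\psi$ takes constant values $b_0,\dots,b_m$, depending on $n$, on the components of $\R^2\setminus\Omega$. It suffices to prove \eqref{katocond} along a subsequence on which $|\bu^n|^2dx$ converges weakly to a measure $\mu$.

Fix $\bff_*\in C_c^\infty(\Omega)$ and $\delta,\vare>0$. Let $z_1,\dots,z_N$ be the atoms of $\mu$ of mass greater than $\vare$. Take $\rho$ so small that the discs $B_{2\sqrt\rho}(z_i)$ are disjoint, those with $z_i\in\Omega$ lie in $\Omega$, and $2\sqrt\rho$ is less than the diameter of each boundary curve. As in \eqref{CL}, there are discs $B_i$ centered at $z_i$, with radii in $(\rho,\sqrt\rho)$, such that the intervals $I_i=\psi(\partial B_i)$ have length at most $C(\log(1/\rho))^{-1/2}$. For small $\rho$ their total length is at most $\delta$. Define
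\[
d(r)=\min_j\Big|[b_j,r]\setminus\bigcup_iI_i\Big|,\qquad k(r)=\min\{1,(2-d(r)/\delta)_+\},
\]
where $[b_j,r]$ is the interval with endpoints $b_j$ and $r$. Then $|k'|\le1/\delta$, and $k$ is constant on each $I_i$. Moreover $k=1$ within distance $\delta$ of $\{b_0,\dots,b_m\}$, and $k=0$ beyond distance $3\delta$.

Let $\kappa=k(\psi)$ outside the discs $B_i$, and let $\kappa$ equal the constant $k(I_i)$ in $B_i$. Then $\bu\cdot\nabla\kappa=0$, and $\kappa\bu$ is a divergence free field in $H^1_0(\Omega)$. When we test \eqref{NS} with it, the nonlinear term $\int\kappa\bu\cdot\nabla|\bu|^2/2$ vanishes. Thus
\begin{equation}\label{localized}
\nu\int\kappa|\nabla\bu|^2\le\int\bff^n\cdot\kappa\bu+\frac\nu\delta\int_{X}|\nabla\bu||\bu|^2,\qquad X=\overline\Omega\setminus\bigcup_iB_\rho(z_i).
\end{equation}

The compact set $X$ contains no atom of mass greater than $\vare$. We can therefore cover it by finitely many discs $B$, of a common radius $r$ and with bounded overlap of the doubled discs, such that $\mu(\overline{2B})\le2\vare$. Summing the Ladyzhenskaya inequality
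\[
\int_B|\bu|^4\le C\int_{2B}|\bu|^2\int_{2B}\big(|\nabla\bu|^2+r^{-2}|\bu|^2\big),
\]
we find $\limsup_n\nu\int_X|\bu|^4\le C\vare$. So the last term of \eqref{localized} has upper limit at most $C\sqrt\vare/\delta$.

Outside the discs $B_i$ we have $\kappa\bu=\nabla^\perp H(\psi)$, where $H(r)=\int_0^rk$ satisfies $|H|\le6(m+1)\delta$. Integrating $\bff_*\cdot\nabla^\perp H(\psi)$ by parts and estimating the contribution of the discs separately, we get
\[
\int\bff^n\cdot\kappa\bu\le C\|\bff^n-\bff_*\|_2+C\delta\|\curl\bff_*\|_1+C\|\bff_*\|_\infty\sqrt{N\rho}.
\]

Finally, $\kappa=1$ in the layer $L_\nu=\{x\in\Omega:\dist(x,\partial\Omega)<\nu\}$ for large $n$. Indeed, by Morrey's inequality, in this layer $\psi$ is within $C\|\bu\|_8\nu^{3/4}\le C\nu^{1/4}$ of some $b_j$. A disc with $z_i\in\Omega$ misses the layer. If $z_i\in\partial\Omega$, then $\partial B_i$ meets $\partial\Omega$, so $k(I_i)=1$. Letting $n\to\infty$ and then $\rho\to0$ in \eqref{localized}, we obtain
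\[
\limsup_{n\to\infty}\ \nu\int_{L_\nu}|\nabla\bu|^2\le C\big(\|\bff-\bff_*\|_2+\delta\|\curl\bff_*\|_1+\sqrt\vare/\delta\big).
\]
We let $\vare\to0$, then $\delta\to0$, then $\bff_*\to\bff$. This proves \eqref{katocond}.

The second assertion follows by Kato's argument \cite{Kato}. Cutting off the stream function of $\bv$ near each boundary curve, we obtain a divergence free field $\bz$, vanishing away from $\overline{L_\nu}$, with $\bz=\bv$ on $\partial\Omega$, $|\bz|\le C$ and $|\nabla\bz|\le C/\nu$. Test \eqref{NS} with $\bv-\bz$. By \eqref{katocond} and the Poincar\'e inequality in the layer,
\[
\Big|\int\bu\otimes\bu:\nabla\bz\Big|\le C\nu\int_{L_\nu}|\nabla\bu|^2\to0,\qquad\nu\Big|\int\nabla\bu:\nabla\bz\Big|\le C\Big(\nu\int_{L_\nu}|\nabla\bu|^2\Big)^{1/2}\to0.
\]
Also $\|\bz\|_2\to0$ and $\nu\int\nabla\bu:\nabla\bv\to0$. Hence $\int(\gamma\bu\cdot\bv-\bu\otimes\bu:\nabla\bv)=\int\bff\cdot\bv+o(1)$. We combine this with the energy identity for $\bu$ and with the equation for $\bv$ tested against $\bu-\bv$. The result is
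\[
\gamma\|\bu-\bv\|_2^2+\nu\|\nabla\bu\|_2^2=-\int(\bu-\bv)\otimes(\bu-\bv):\nabla\bv+o(1).
\]
Since $\|\nabla\bv\|_\infty<\gamma$, it follows that $\bu^n\to\bv$ in $L^2(\Omega)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rothe}]
We first solve the inviscid scheme. Let $\oo^0=\curl\bv(0)$, and let $\mathcal K[q]$ denote the divergence free field, tangent to $\partial\Omega$, whose curl is $q$. For $\Lambda\ge2$ set
\[
Y_\Lambda=\{q:\ \|q\|_\infty\le\|\oo^0\|_\infty,\ \|\nabla q\|_\infty\le\Lambda\}.
\]
This is a compact convex subset of $C(\overline\Omega)$. By the classical logarithmic estimate for the Biot-Savart law, $\mathcal K[q]\in C^1(\overline\Omega)$ and $\|\nabla\mathcal K[q]\|_\infty\le A\log\Lambda$ for $q\in Y_\Lambda$, where $A=A(\Omega,\|\oo^0\|_\infty)$.

Suppose that $\oo^{j-1}\in Y_{\Lambda_{j-1}}$ and $\tau A\log(2\Lambda_{j-1})\le1/2$. For $q\in Y_{2\Lambda_{j-1}}$, let $X_s$ be the flow of $\mathcal K[q]$, and put
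\[
\tilde q=\int_0^\infty e^{-s}\,\oo^{j-1}\circ X_{-\tau s}\,ds.
\]
Then $\tilde q+\tau\mathcal K[q]\cdot\nabla\tilde q=\oo^{j-1}$, and $\tilde q\in Y_{\Lambda_j}$ with
\[
\Lambda_j=\frac{\Lambda_{j-1}}{1-\tau A\log(2\Lambda_{j-1})}\le2\Lambda_{j-1}.
\]
The map $q\mapsto\tilde q$ is continuous, so by Schauder's theorem it has a fixed point $\oo^j\in Y_{\Lambda_j}$. We have $\log(2\Lambda_j)\le(1+2\tau A)\log(2\Lambda_{j-1})$. Hence, for small $\tau$, the construction continues for all $j\le T/\tau+1$, with $\Lambda_j$ bounded independently of $\tau$.

Since $\Omega$ is simply connected, $\bv^j=\mathcal K[\oo^j]$ solves the steady Euler equations with friction $1/\tau$ and force $\bv^{j-1}/\tau$. Also $\|\nabla\bv^j\|_\infty<1/\tau$ for small $\tau$. Theorem \ref{kato} and induction on $j$ show that $\bu^j\to\bv^j$ in $L^2(\Omega)$ as $\nu\to0$, for each fixed small $\tau$.

It remains to let $\tau\to0$. Since $|\oo^j-\oo^{j-1}|\le C\tau$, the piecewise linear interpolants of the $\oo^j$ are uniformly Lipschitz on $[0,T]\times\Omega$. Each of their uniform limits is a Lipschitz solution of the Euler vorticity equation with datum $\oo^0$, and so it equals $\curl\bv$ by uniqueness. Therefore $\max_j\|\bv^j-\bv(j\tau)\|_2\to0$.
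\end{proof}

We close with an explicit family of solutions which shows that Theorem \ref{main} is sharp, apart from the logarithm. Let $\Omega$ be the unit disc, $\gamma>0$ and $\bff=x^\perp$, so that $G=2$. Let $I_1$ be the modified Bessel function, and set
\[
\bu=\frac1\gamma\big(r-b(r)\big)\frac{x^\perp}{r},\qquad r=|x|,\qquad b(r)=\frac{I_1(\lambda r)}{I_1(\lambda)},\qquad\lambda=\sqrt{\gamma/\nu}.
\]

\begin{prop}\label{example}
The field $\bu$ solves \eqref{NS}, and $\nu\|\nabla\bu\|_2^2\sim\pi\gamma^{-3/2}\sqrt\nu$ as $\nu\to0$. Its limit attains both bounds in Theorem \ref{main}(3).
\end{prop}

\begin{proof}
Bessel's equation gives $\gamma\bu-\nu\Delta\bu=\bff$. For a circular flow $(\bu\cdot\nabla)\bu$ is a gradient, and $\bu=0$ at $r=1$. So $\bu$ solves \eqref{NS}. From $I_1(y)\sim e^y/\sqrt{2\pi y}$ we get $\int_0^1br^2\,dr\sim1/\lambda$ and $\int_0^1b^2r\,dr\sim1/(2\lambda)$. The energy identity then gives
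\[
\nu\|\nabla\bu\|_2^2=\int(\bff-\gamma\bu)\cdot\bu=\frac{2\pi}{\gamma}\int_0^1b\,(r-b)\,r\,dr\sim\frac{\pi}{\gamma\lambda}=\pi\gamma^{-3/2}\sqrt\nu.
\]
The limit is $x^\perp/\gamma$ in the disc. Its vorticity equals $2/\gamma=G/\gamma$ inside, together with a sheet of density $-1/\gamma$ on the circle. The total variation is $4\pi/\gamma=2G|\Omega|/\gamma$.
\end{proof}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{AD} A. Alexakis and C. R. Doering. Energy and enstrophy dissipation in steady state 2d turbulence. \emph{Phys. Lett. A}, 359:652--657, 2006.

\bibitem{Am} C. J. Amick. On Leray's problem of steady Navier-Stokes flow past a body in the plane. \emph{Acta Math.}, 161:71--130, 1988.

\bibitem{BCT} V. Barcilon, P. Constantin, and E. S. Titi. Existence of solutions to the Stommel-Charney model of the Gulf Stream. \emph{SIAM J. Math. Anal.}, 19:1355--1364, 1988.

\bibitem{BLN} T. Barker, M. C. Lopes Filho, and H. J. Nussenzveig Lopes. Absence of local anomalous dissipation and local energy balance in 2D incompressible flows away from the boundary. arXiv:2606.04218, 2026.

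\bibitem{Ba} G. K. Batchelor. On steady laminar flow with closed streamlines at large Reynolds number. \emph{J. Fluid Mech.}, 1:177--190, 1956.

\bibitem{CIZ} V. Chepyzhov, A. Ilyin, and S. Zelik. Vanishing viscosity limit for global attractors for the damped Navier-Stokes system with stress free boundary conditions. arXiv:1706.00607, 2017.

\bibitem{CLNV} P. Constantin, M. C. Lopes Filho, H. J. Nussenzveig Lopes, and V. Vicol. Vorticity measures and the inviscid limit. arXiv:1809.03661, 2018.

\bibitem{CR} P. Constantin and F. Ramos. Inviscid limit for damped and driven incompressible Navier-Stokes equations in $\R^2$. \emph{Comm. Math. Phys.}, 275:529--551, 2007.

\bibitem{CV} P. Constantin and V. Vicol. Remarks on high Reynolds numbers hydrodynamics and the inviscid limit. \emph{J. Nonlinear Sci.}, 28:711--724, 2018.

\bibitem{De} K. Deimling. \emph{Nonlinear Functional Analysis}. Springer, 1985.

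\bibitem{DNY} N. De Nitti, L. Niebel, and J. Yang. A Liouville theorem for the two-dimensional stationary hypodissipative Navier-Stokes system. arXiv:2608.16437, 2026.

\bibitem{DP} L. De Rosa and J. Park. Dissipation concentration in two-dimensional fluids. arXiv:2508.01440, 2025.

\bibitem{DF} C. R. Doering and C. Foias. Energy dissipation in body-forced turbulence. \emph{J. Fluid Mech.}, 467:289--306, 2002.

\bibitem{FGLT} M. Fei, C. Gao, Z. Lin, and T. Tao. Prandtl-Batchelor flows on a disk. \emph{Comm. Math. Phys.}, 397, 2023.

\bibitem{GM} D. G\'erard-Varet and Y. Maekawa. Sobolev stability of Prandtl expansions for the steady Navier-Stokes equations. \emph{Arch. Ration. Mech. Anal.}, 233, 2019.

\bibitem{GW} D. Gilbarg and H. F. Weinberger. Asymptotic properties of steady plane solutions of the Navier-Stokes equations with bounded Dirichlet integral. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 5:381--404, 1978.

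\bibitem{GXX} C. Gui, C. Xie, and H. Xu. A selection principle for 2D steady Euler flows via the vanishing viscosity limit. arXiv:2601.08647, 2026.

\bibitem{GI} Y. Guo and S. Iyer. Validity of steady Prandtl layer expansions. \emph{Comm. Pure Appl. Math.}, 76, 2023.

\bibitem{Kato} T. Kato. Remarks on zero viscosity limit for nonstationary Navier-Stokes flows with boundary. In \emph{Seminar on Nonlinear Partial Differential Equations}, pages 85--98. Springer, 1984.

\bibitem{Li} P.-L. Lions. The concentration-compactness principle in the calculus of variations. The limit case, Part 1. \emph{Rev. Mat. Iberoamericana}, 1:145--201, 1985.

\bibitem{NPR} A. Novikov, G. Papanicolaou, and L. Ryzhik. Boundary layers for cellular flows at high P\'eclet numbers. \emph{Comm. Pure Appl. Math.}, 58:867--922, 2005.

\bibitem{RY} P. B. Rhines and W. R. Young. How rapidly is a passive scalar mixed within closed streamlines? \emph{J. Fluid Mech.}, 133:133--145, 1983.

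\end{thebibliography}
}

\end{document}
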